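\documentclass{article}
\usepackage{amsmath,amssymb}

\def\E{\mathop{\hbox{\sf E}}\nolimits}
\def\P{\mathop{\hbox{\sf P}}\nolimits}
\def\Q{\mathop{\hbox{\sf Q}}\nolimits}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\calT{{\cal T}}
\def\calL{{\cal L}}
\def\calF{{\cal F}}
\def\proof{\par\noindent{\bf Proof.\ }}
\def\proofof#1{\par\noindent{\bf Proof of #1.\ }}
\def\eop{\hfill$\square$\vskip 3mm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{conjecture}{Conjecture}

\begin{document}
\title{A stable flat phase of random planar triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We weight the triangulations of the sphere by a bounded interaction of finite range, so that no
triangulation is forbidden. For an open set of such interactions the random triangulation is flat:
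in every infinite volume limit the ball of radius $R$ has volume of order $R^2$, and the rescaled
graph converges to a normed plane. Thus two-dimensional dynamical triangulations have a stable
phase which is neither pure gravity nor a branched polymer.
\end{abstract}

\section*{Introduction}

In the uniform infinite planar triangulation (UIPT) of Angel and Schramm \cite{AS}, the ball of
radius $R$ has volume about $R^4$ \cite{A}. Krikun \cite{K} found the limit law of its outer
boundary length, which is of order $R^2$, and conjectured that his description persists for another
class of triangulations. Such universality has since been confirmed many times. The Brownian sphere
is the scaling limit of many classes of maps \cite{LG,Mi}, and it survives local modifications of the
distance \cite{CLG}; see \cite{St} for recent results and references.

Behind these results stands a question about arbitrary local weights. Kazakov, Staudacher and
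Wynter \cite{KSW} asked whether couplings that favour flat configurations can produce ``a new phase of
essentially flat metrics'', or whether pure gravity always returns at large distances, ``whatever these
new couplings are''. They solved a model with curvature weights and found no flat phase at any finite
coupling. The instability argument of \cite{SW} and the simulations of \cite{BCT} point the same way.

We prove that a flat phase exists. It occurs for a bounded, finite-range function of the triangulation
alone, and it is stable under all small bounded perturbations of a given range. The interaction favours a
non-periodic pattern, which binds dislocations, curvature defects and baby universes into small clusters.

Several ideas are borrowed. The pattern comes from the fixed-point construction of robust tile sets by
Durand, Romashchenko and Shen \cite{DRS}, to which we add a balancing property. Mi\c ekisz \cite{M}
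showed that balanced pattern counts govern the stability of non-periodic ground states on a fixed lattice;
for non-periodic Gibbs states on $\Z^4$ see \cite{MT}. Removing defects scale by scale follows \cite{G,GKK},
and Lemma \ref{l.swap} is a form of van den Berg's exchange argument \cite{vdB}. Our main task is to make
these ideas work when the lattice itself is summed over.

Section 1 states the results. Section 2 represents a triangulation by a hierarchy of defects and counts the
defects. Section 3 proves a Peierls estimate at every scale. Section 4 fixes the number of triangles and
proves the theorems. Section 5 discusses their scope. The tile set and one estimate on independent
variables are left to the appendix.

\section{Definitions and results}

\subsection{Triangulations with interaction}

By a {\em triangulation} we mean a triangulation of the oriented sphere without loops (type II, as in \cite{K}).
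Its number of triangles $|T|$ is even. A root is an oriented edge, and the root triangle lies on its left.
The ball $B_R(T,\Delta)$ consists of the triangles all of whose vertices are within graph distance $R$ of the
triangle $\Delta$.

\begin{definition}
An {\em interaction of range $r$} is a bounded real function $h(T,\Delta)$ that depends only on the
isomorphism class of $(B_r(T,\Delta),\Delta)$. The associated random triangulation $T_n$ has the law
\[ \P\{T_n=T\}=\frac1{Z_n}\exp\Big(-\sum_{\Delta\in T}h(T,\Delta)\Big) \]
on rooted triangulations with $n$ triangles.
\end{definition}

\begin{definition}
A rooted triangulation is {\em $\eps$-flat at scale $R$} if the ball of radius $R$ around the root triangle
has between $(6-\eps)R^2$ and $(6+\eps)R^2$ triangles, and its vertex set, with the distance of $T$, is within
Gromov--Hausdorff distance $\eps R$ of a ball of radius $R$ in the regular triangular lattice.
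\end{definition}

\subsection{Main results}

\begin{theorem}\label{t.flat}
For every $\eps\in(0,1)$ there is an interaction $\chi$ with values in $\{0,1\}$ and the following property.
For all $r,J$ there is $\beta_0$ such that, if $h=\beta\chi+\psi$ with $\beta\ge\beta_0$, $\psi$ of range $r$
and $|\psi|\le J$, then
\[ \lim_{R_0\to\infty}\liminf_{n\to\infty}
 \P\{T_n\mbox{ is $\eps$-flat at all scales }R\in[R_0,n^{0.3}]\}=1. \]
\end{theorem}

When $r$ is at least the range of $\chi$, these interactions include an open subset of the space of
interactions of range $r$ with the uniform norm. The next two theorems hold for the same interactions.

\begin{theorem}\label{t.plane}
The laws of $T_n$ are tight in the local topology. Every subsequential limit $T_\infty$ is almost surely
$\eps$-flat at all large scales. Moreover $R^{-1}T_\infty$ converges almost surely as $R\to\infty$, in the
pointed Gromov--Hausdorff sense, to $\R^2$ equipped with a (possibly random) norm.
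\end{theorem}

\begin{theorem}\label{t.count}
There is $\mu\in\R$ such that $\exp(-n^{0.35})\le Z_ne^{\mu n}\le n^{-100}$ for all large even $n$.
\end{theorem}

For comparison, when $h=0$ the diameter has order $n^{1/4}$, the local limit is the UIPT, and the correction to
the exponential growth of $Z_n$ is $n^{-5/2}$.

\section{Hierarchical representation}

\subsection{The interaction}

A {\em tile set} is a finite set with a horizontal and a vertical matching relation. An array of tiles is
{\em correct} if adjacent tiles match.

\begin{lemma}\label{l.tiles}
There are an even number $M\ge10^6$, a nonempty tile set $\tau$ and an injection $\sigma$ from $\tau$ to
correct $M\times M$ blocks with the following properties.
\begin{itemize}
\item[(T1)] Each tile has a position in $(\Z/M\Z)^2$, and matching tiles have consecutive positions.
The blocks $\sigma(t)$ are exactly the correct $M\times M$ blocks with position $0$ in the lower left corner.
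Two blocks $\sigma(t),\sigma(t')$ match along a side if and only if $t,t'$ do.
\item[(T2)] A correct $4\times4$ block with its four central tiles missing has exactly one correct completion.
\item[(T3)] For a function $g$ on correct $3\times3$ blocks, let $\calL g(b)$ be the sum of $g$ over the
$3\times3$ subblocks of $\sigma(b)$ centred in its middle $M\times M$ square. Then $\calL^4g$ is constant.
\item[(T4)] Any two blocks $\sigma(t),\sigma(t')$ placed side by side have at most $M^{0.01}$ mismatches.
\end{itemize}
\end{lemma}
The proof is in the appendix.

Fix $\eta\le1/100$, small in terms of $\eps$. Draw the regular triangular lattice on $\Z^2$ by adding the
diagonals of direction $(1,1)$, and write $|\cdot|_\triangle$ for its distance. Take $K$ large. For each
$t\in\tau$ choose a nonempty set $F_t$ of diagonals, at mutual distances at least $1/\eta$ and within $K/100$ of
the centre of $[0,K]^2$. Choose them so that an orientation-preserving symmetry of the lattice maps $F_t$ onto
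$F_{t'}$ only if it is the identity and $t=t'$. Let $G_t$ be the square $[0,K]^2$ with the edges of $F_t$ flipped.

\begin{definition}
Replace every tile $t$ of a correct $9\times9$ block by $G_t$. The central square of an
orientation-preserving embedded copy of the result in $T$ is a {\em plaquette} of $T$. A triangle that lies in no
plaquette is a {\em defect}. The interaction $\chi$ is the indicator of the defects, and $D(T)$ is their number.
\end{definition}

If two plaquettes share a vertex, then the second is one of the nine central squares in the block of the first,
with the same tile and orientation. Indeed, it lies in the interior of that block. In both, the flipped edges are
those joining two vertices of degree $7$. After undoing the flips we have a piece of the regular lattice embedded
in the regular lattice, necessarily by a symmetry. This symmetry maps one set $F_{t'}$ onto a $K\Z^2$-translate
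of some $F_t$, and the claim follows.

So the union $X$ of the plaquettes is locally a subcomplex of the square grid, and adjacent plaquettes carry
matching tiles. Unless we speak of graph distance, we now take the side of a plaquette as the unit of length and
use the norm $\ell^\infty$. Corners of plaquettes are called {\em sites}. By Euler's formula, $D(T)\ge1$.

\subsection{Cells and holes}

A {\em cell of order $m$} is a copy of $\sigma^m(t)$ immersed in $X$. By (T1) and induction on $m$, distinct
cells of order $m$ have disjoint interiors, and two of them that share a segment share a whole side and carry
matching tiles. Thus they form a complex of the same kind as $X$.

Put $L_k=M^{m_0+k}$, where $m_0$ is large in terms of $\eta$ and $r$. Cells of side $L_k$ are said to have
{\em level $k$}. The letter $C$ denotes constants that may depend on $\tau,\eta,K,L_0,r,J$, but not on $\beta$, $k$ or $n$.

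\begin{definition}
A {\em brick} of level $k$ is the central cell of a $3\times3$ block of cells of level $k$. A {\em hole} of
level $k$ is a connected component of the closure of the complement of these bricks. A {\em piece} is a brick
not contained in a brick of the next level, or a triangle not contained in any brick. Such a triangle has level $-1$.
\end{definition}

The nine cells of a block have distinct positions, so the interior of the block is embedded. Every cell of level
$k-1$ within distance $L_k/2$ of a brick of level $k$ is a brick. Hence the pieces tile the sphere, and the levels
of two pieces that touch differ by at most one.

Let $\delta(x)$ be the largest $\rho$ such that the open square of half-side $\rho$ centred at $x$ immerses in
$X$, with $\delta=0$ on the defects. This is the distance from $x$ to the defects. By (T1),
\begin{equation}\label{e.depth}
\delta(x)>3L_k\ \Longrightarrow\ x\mbox{ lies in a brick of level }k\ \Longrightarrow\ \delta(x)\ge L_k.
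\end{equation}

Call the components of $\{\delta\le\rho\}$ the {\em $\rho$-clusters}. Let $h(\rho)$ be their number, which is
non-increasing, and let $\ell(\rho)$ be the perimeter of $\{\delta>\rho\}$. The following is a lattice version of
Fiala's inequality for parallel sets \cite{F}: for integers $\rho,R\ge0$,
\begin{equation}\label{e.par}
\begin{split}
\ell(\rho+R)&\le\ell(\rho)+8Rh(\rho),\\
{\rm area}\{\rho<\delta\le\rho+R\}&\le R\ell(\rho)+4R^2h(\rho).
\end{split}
\end{equation}
To prove it, increase $\rho$ in steps of $1/2$. The set $\{\delta>\rho\}$ is the interior of a square complex, and
the next complex is formed by the unit squares centred at its interior vertices. Let the boundary have $n_+$ convex
and $n_-$ reflex corners. The Euler characteristic is $(n_+-n_-)/4$, and by planarity it is at least $-h$.
Each new boundary side crosses an edge from an old boundary vertex to an interior vertex, so the new perimeter is
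at most $\ell+n_--n_+\le\ell+4h$. The area lost is $(2\ell+n_--n_+)/4\le\ell/2+h$. Summing over $2R$ steps gives
(\ref{e.par}).

\subsection{Islands}

\begin{definition}
A {\em frame} of level $k$ is an embedded annulus of twelve cells of level $k$, arranged as a $4\times4$ block
without its centre. Its {\em disc} is the closed disc bounded by its inner boundary, on the side away from the frame.
A hole of level $k$ is an {\em island} if, for some frame of level $k$, it contains the disc and is contained in the
union of the disc and the frame.
\end{definition}

If several frames are possible, we choose one by a fixed rule that depends only on the island and the bricks
touching it. We write $\gamma$ for the disc together with its frame, and $D(\gamma)$ for the number of defects in the
disc. To {\em fill} the island is to replace the disc by the four cells given by (T2).

The frame is much wider than nine plaquettes, so filling affects no plaquette, and no cell of level at most $k$,
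outside the disc. In particular $D(T)$ decreases by exactly $D(\gamma)$. A cell of the frame is either a brick or is
bordered by bricks on the outside of the frame. In both cases it has its outer neighbours, so all sixteen cells are
bricks after filling. Cells outside the frame do not touch the disc, and keep their status. Therefore the holes of level
at most $k$ outside the island do not change. Neither does the property of being an island, since the frame of an
island consists of cells that touch it.

Let $\calT_k$ be the set of triangulations with no islands of level below $k$. Filling all islands of level $k$ maps
$\calT_k$ to $\calT_{k+1}$. Starting from any $T=T^{(0)}$ we get a sequence $T^{(k)}\in\calT_k$. A frame is
determined by its lower left cell, and filling adds at most four cells, so
\begin{equation}\label{e.five}
|T^{(k)}|\le5^k|T|.
\end{equation}
Since $M^2>5$, the sequence ends in a {\em clean} triangulation, one with no islands at all.

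The inverse of filling one island of a triangulation in $\calT_k$ is an {\em insertion} of level $k$. It is specified
by $\gamma$ and by its {\em centre}, the site in the middle of the four cells it replaces. Its {\em support} is the
union of the bricks of level $k$ that it destroys. By the above, the cells of level $k$ in or touching the support
must be bricks, and then their tiles decide whether the insertion is possible. The union of the $3\times3$ blocks of
these bricks is the {\em zone} of the insertion. It contains the $6\times6$ block around the centre and lies within
distance $4L_k$ of the centre. We have obtained the following description.

\begin{lemma}\label{l.gas}
The triangulations in $\calT_k$ that are mapped to a given $S\in\calT_{k+1}$ are the triangulations $S^\Gamma$
produced by sets $\Gamma$ of insertions of level $k$ in $S$ with pairwise disjoint supports. The set $\Gamma$ is
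determined up to automorphisms of $S$.
\end{lemma}

\subsection{Island enumeration}

A cone point of angle $4\pi$, or a narrow neck between two large sheets, can be far from all other defects and yet
cannot be filled. The next lemma uses planarity to show that such defects never dominate.

\begin{lemma}\label{l.pieces}
Let $T\in\calT_k$. (a) $T$ has at most $CD(T)$ pieces of level below $k$.
(b) An island of level $k$ in $T$ contains at most $CD(\gamma)$ pieces.
\end{lemma}

\proof In case (a) put $D=D(T)$. In case (b) put $D=D(\gamma)$, replace the outside of the frame by the infinite
square grid, and compute $\delta$ in the resulting plane. Inequalities (\ref{e.par}) hold there too.

In case (b) we have $\delta\le3L_k$ on the boundary of the disc. Otherwise a flat square would contain this boundary
and its inside, and the disc would consist of four bricks. In particular $D\ge1$. By (\ref{e.depth}), points of the
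disc farther than $3L_k$ from its boundary also have $\delta\le3L_k$. So $\delta\le6L_k$ on the island.

In both cases, therefore, the pieces of level $i\ge0$ that we must count lie in $\{L_i\le\delta\le6L_{i+1}\}$.
Put $h_i=h(L_i)$ and $\ell_i=\ell(L_i)/L_i$. Note that $h(0)\le D$ and $\ell(0)\le3D$. By (\ref{e.par}) there are at
most $C(h_i+\ell_i)$ such pieces, and at most $CD$ pieces of level $-1$. Let $I\le k$ be the largest index such that
$\delta>L_I$ somewhere; if there is none, we are done. Since $\ell_0\le11D$ and $\ell_{i+1}\le\ell_i/M+8h_i$,
\begin{equation}\label{e.sum}
\sum_{i\le I}\ell_i\le22D+16\sum_{i\le I}h_i.
\end{equation}
It remains to show that $\sum_{i\le I}h_i\le CD$.

Fix $i\le I-4$ and put $\rho=L_i$, $a=100\rho$, $R=100a$, $L=L_{i+1}$. Call a $\rho$-cluster $H$ {\em lonely} if its
perimeter is at most $a$ and it is the only $\rho$-cluster in its $L_{i+3}$-cluster.

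{\em Claim. The points of $\{\delta>\rho\}$ within distance $R$ of a lonely cluster cover an area of at least $7R^2$.}

Let $N$ be the $4L_{i+2}$-cluster containing $H$. The set $N\setminus H$ is flat and carries the closed
$\R^2$-valued form $dz$ given by the grid coordinates. Let $c$ be a simple loop in its interior. Apply Stokes' formula
to the part of $N$ on the side of $c$ that does not contain $H$. It shows that $\oint_cdz$ is the integral of $dz$ over
a cycle in $\{\delta=4L_{i+2}\}$. By (\ref{e.depth}) this cycle runs inside the union of the bricks of level $i+2$,
where coordinates modulo $L_{i+2}$ are well defined. Hence $\oint_cdz\in L_{i+2}\Z^2$, and $dz$ has a primitive $z$ with
values in $\R^2/L_{i+2}\Z^2$.

Each complementary component of $H$ has a connected boundary of length at most $a$. In each of them normalize $z$ so
that $|z|\le a$ on this boundary. A point $x\in N\setminus H$ is joined to $H$ by a straight segment of length
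$\delta(x)-\rho$. So on the part of $N\setminus H$ where $\delta-\rho<10L$ we may regard $z$ as $\R^2$-valued, and there
\begin{equation}\label{e.dev}
\big|\,|z(x)|-(\delta(x)-\rho)\,\big|\le a.
\end{equation}
Thus $z$ is a proper local isometry over the annulus $\{2a\le|z|\le9L\}$, that is, a covering of some total degree
$\nu$. If $\nu\ge2$, the area in the claim is at least $8((R-a)^2-4a^2)\ge7R^2$. If $\nu=0$, then $\delta<\rho+4a$ on $N$.
Then $N$ is the whole surface, which contradicts $i<I$.

Suppose $\nu=1$. Then the annulus is embedded, and by (\ref{e.dev}) we have $\delta\le4a$ on its inner side. For each
mesh $M^m\le L$, the squares of a grid of that mesh that lie in the annulus form an edge-connected set. By (T1) and
induction on $m$, there is a grid of mesh $L$ all of whose squares in the annulus are cells. Take the vertex of this grid
nearest to $0$ and the frame centred there. The twenty cells around this frame are bricks. The centre of a cell of level
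$i+1$ in its disc has $\delta\le L+4a<3L/2$, so that cell is not a brick. We have found an island of level $i+1<k$ in $T$,
which is impossible. The claim is proved.

The regions in the claim are disjoint for distinct lonely clusters. By (\ref{e.par}), there are at most
$\frac47h_i+\ell_i/100$ lonely clusters. At most $\ell_i/100$ clusters have perimeter above $a$, and at most
$2(h_i-h_{i+3})$ share their $L_{i+3}$-cluster with another. Hence
\[ \tfrac37h_i\le\ell_i/50+2(h_i-h_{i+3}),\qquad i\le I-4. \]
Sum over $i$, use $h_i\le D$ for the last four indices, and apply (\ref{e.sum}). Since $16/50<3/7$, we get
$\sum h_i\le CD$.
\eop

\begin{lemma}\label{l.count}
Counting all levels together, at most $C^D$ different $\gamma$ with $D(\gamma)=D$ occur in insertions. If $\gamma$ has
level $k$, then $k\le CD(\gamma)$ and its disc has at most $CD(\gamma)L_k^2$ triangles. There are at most $C^D$ clean
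triangulations with $D$ defects, and each has at most $C^D$ triangles.
\end{lemma}

\proof Regard the pieces of the disc, or of the clean triangulation, as the faces of a planar map whose vertices are their
corners. Each piece has bounded degree, because neighbouring levels differ by at most one. So the map has at most $CD$
edges, and there are at most $C^D$ such maps \cite{T}. Bounded labels suffice to record the tile and orientation of each
brick, the places of the vertices on its boundary, the differences of neighbouring levels, and which pieces are triangles.
Together with the twelve tiles of the frame and a marked corner, these data determine the triangulation.

Some piece is a triangle, so all pieces have level at most $CD$. This gives the bound on the size of a clean triangulation.
The boundary of a disc has length $8L_k$ and is covered by $CD$ pieces, so $k\le CD$. Finally, a piece in the disc has at
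most $2K^2L_k^2$ triangles.
\eop

For $\gamma$ of level $k$ put $|\gamma|=C_1D(\gamma)L_k^2$. The integer $C_1$ is so large that $|\gamma|$ exceeds $5L_k$ and
the numbers of triangles added and removed by the insertion. By Lemma \ref{l.count}, $|\gamma|\le C^{D(\gamma)}$, and
\begin{equation}\label{e.small}
\kappa=\sum_\gamma|\gamma|\,e^{-\beta D(\gamma)/400}\longrightarrow0\qquad(\beta\to\infty),
\end{equation}
where the sum is over all levels. In particular, for large $\beta$,
\[ \theta_k=\sum_{\gamma\ {\rm of\ level}\ k}e^{-\beta D(\gamma)/2}\le L_k^{-200}. \]

\section{Peierls estimate}

\subsection{Effective weights}

For $|\mu|\le J+1$ define weights $W_k$ on $\calT_k$ by
\[ W_0(T)=\exp\Big(\mu|T|-\beta D(T)-\sum_\Delta\psi(T,\Delta)\Big),\qquad
 W_{k+1}(S)=\sum_\Gamma W_k(S^\Gamma). \]
A {\em history} of $S\in\calT_k$ is a sequence $\Gamma_{k-1},\ldots,\Gamma_0$ of sets of insertions, as in Lemma
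\ref{l.gas}, applied in this order. We give it the weight $W_0$ of the triangulation it produces. The total weight is
$W_k(S)$, and dividing by it we get a random history.

The goal of this section is to choose $\mu$ so that, for every $k$, every $T\in\calT_k$ and every insertion $\gamma$ of
level $k$ in $T$,
\begin{equation}\tag{P$_k$}
W_k(T^\gamma)\le e^{-\beta D(\gamma)/2}\,W_k(T).
\end{equation}
Up to and including Lemma \ref{l.free} we assume (P$_j$) for $j<k$, and we take $\beta$ large. In particular $W_k$ is
finite. We may also give each insertion of the top level $k-1$ an extra weight $t\in(0,1]$. Nothing in the next two
subsections changes if we do.

\subsection{A dominating branching process}

Given the higher levels and the rest of $\Gamma_j$, an insertion $\gamma$ belongs to $\Gamma_j$ with probability at most
$e^{-\beta D(\gamma)/2}$. So a random history can be coupled, level by level, with the following larger forest. At every
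site of $S$, each $\gamma$ of each level $j<k$ is present independently with probability $e^{-\beta D(\gamma)/2}$, whether
it fits there or not. At each site inside the disc of a present $\gamma$ we repeat the construction with the levels below $j$.

Let $\xi_v$ be the sum of $|\gamma|$ over the tree rooted at the site $v$ of $S$. These variables are independent and
identically distributed. The history changes the number of triangles by at most $\sum_v\xi_v$.

\begin{lemma}\label{l.mom}
We have $\|\xi_v\|_{200}\le2\kappa$. If $0\le\lambda\le1/(2C_1L_{k-1}^2)$, then $\E e^{\lambda\xi_v}\le e^{\lambda/10}$.
\end{lemma}

\proof Let $\xi^{(j)}$ be the variable built from the levels below $j$. To obtain $\xi^{(j+1)}$ we add, for each present
$\gamma$ of level $j$, the number $|\gamma|$ and at most $|\gamma|$ independent copies of $\xi^{(j)}$. By Minkowski's inequality,
\[ 1+\|\xi^{(j+1)}\|_{200}\le\big(1+\|\xi^{(j)}\|_{200}\big)
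 \Big(1+\sum_{\gamma\ {\rm of\ level}\ j}|\gamma|e^{-\beta D(\gamma)/400}\Big). \]
This gives the first bound. Let $a_j=\log\E e^{\lambda\xi^{(j)}}$. As long as $a_j\le\lambda$,
\[ a_{j+1}-a_j\le\sum_\gamma e^{-\beta D(\gamma)/2}\big(e^{2\lambda|\gamma|}-1\big)
 \le2\lambda\sum_\gamma|\gamma|e^{(1-\beta/2)D(\gamma)}, \]
with sums over level $j$. So $a_k\le2\kappa\lambda$.
\eop

A {\em box} of radius $R$ is an embedded square of plaquettes of half-side $R$; we identify it with a square in the plane.
The {\em shadow} of a site $v$ with $\xi_v>0$ is the closed square of half-side $\xi_v$ centred at $v$. The box is
{\em sparse} if, for every connected union of segments of total length $\ell\ge0$ in the plane, the sites of the box whose
shadows meet this set satisfy
\[ \sum\xi_v\le\eta\ell+R^{1/4}. \]

\begin{lemma}\label{l.sparse}
A box of radius $R$ is sparse with probability at least $1-CR^{-20}$, where $C$ depends only on $\eta$.
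\end{lemma}
This is a lattice animal estimate, proved in the appendix.

Consider a connected union of shadows from a sparse box, or from two configurations that are both sparse in it. Let $\Pi$
be the sum of the half-sides of its maximal shadows. Their boundaries form a connected set of length at most $8\Pi$. Hence
$\Pi\le2(8\eta\Pi+R^{1/4})$, and the union has diameter at most $8R^{1/4}$.

A point of $S$ is {\em touched} by a history if it lies in the zone of one of its insertions. From such a point, walk
inside the zone towards the centre. Either we reach the centre through points of $S$, or we first hit the boundary of a
disc inserted at a higher level, and then we repeat with that insertion. It follows that
\begin{equation}\label{e.touch}
\begin{array}{l}
\mbox{a touched point is within distance $5L_j$ of a site $v$ of $S$}\\
\mbox{which is the centre of an insertion of some level $j$.}
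\end{array}
\end{equation}
For this site $\xi_v\ge5L_j$.

\subsection{Exchanging histories}

Let $S,S'\in\calT_k$ contain the same embedded square annulus of plaquettes, of width $R\ge L_0/M^5$ and outer side at most
$100R$. Suppose that the triangulations $S_1,S_2$ obtained by exchanging the parts inside the annulus also belong to
$\calT_k$. Given histories of $S$ and $S'$, a {\em free circuit} is a simple closed path through centres of plaquettes, going
around the middle third of the annulus, that is touched by neither history.

\begin{lemma}\label{l.swap}
Independent random histories of $S$ and $S'$ have a free circuit with probability at least $1-CR^{-20}$, where $C$ depends only
on $\eta$. Exchanging the insertions inside the first free circuit, in a fixed order of circuits, is a bijection onto the pairs
of histories of $S_1,S_2$ with a free circuit. It preserves the product of the two weights.
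\end{lemma}

\proof Take a bounded number of boxes of radius $R'=\lfloor R/10\rfloor$ in the annulus, such that the concentric squares of
radius $R'/4$ cover its middle third. A box that is still untouched meets a bounded number of cells of any level $j$ with
$L_j\ge R'/100$. So the probability that an insertion of such a level touches it is at most $C\sum\theta_j\le CR^{-20}$, the sum
being over these levels. Suppose that this happens for no box, and that all boxes are sparse for both histories. By the walk
that proved (\ref{e.touch}), the touched points in the central half of a box lie in shadows of sites of that box. So the touched
set has no connected subset crossing the middle third, provided $R$ is large, and a free circuit exists.

Every zone lies on one side of a free circuit, and every disc is at distance at least $2L_0$ from it. Whether an insertion is
possible depends only on its zone and the four layers of squares around it. The exchanged histories are therefore valid. The
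exchange preserves the union of the two touched sets in the annulus, so it preserves the first free circuit and is its own
inverse. Finally, a strip around the circuit wider than the ranges of $\chi$ and $\psi$ is the same in all four resulting
triangulations. So each triangle keeps its energy.
\eop

\subsection{Free energy}

\begin{lemma}\label{l.free}
There are numbers $u_k(T,x)$ with $|u_k|\le C$, indexed by the plaquettes $x$ of $T\in\calT_k$, such that
\begin{equation}\label{e.u}
\log W_k(T)=\sum_{{\rm defects}\ \Delta}\big(\mu-\beta-\psi(T,\Delta)\big)+\sum_xu_k(T,x).
\end{equation}
There is a number $f_k=f_k(\mu)$ such that, for every brick $F$ of any level $i$ in any $T\in\calT_k$,
\begin{equation}\label{e.f}
\Big|\sum_{x\subset F}u_k(T,x)-f_kL_i^2\Big|\le CL_i^{-8}.
\end{equation}
Moreover $0\le f_{j+1}-f_j\le\theta_j$ for $j<k$.
\end{lemma}

\proof For $j<k$ regard $T$ as an element of $\calT_{j+1}$, and give weight $t$ to each insertion of level $j$. Let
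$p_{j,t}(T,x)\le t\theta_j$ be the probability that the lower left corner of $x$ is the centre of such an insertion.
Differentiating in $t$ gives
\[ \log\frac{W_{j+1}(T)}{W_j(T)}=\sum_x\int_0^1p_{j,t}(T,x)\frac{dt}t. \]
So (\ref{e.u}) holds with
\[ u_k(T,x)=\sum_{\Delta\subset x}\big(\mu-\psi(T,\Delta)\big)+\sum_{j<k}\int_0^1p_{j,t}(T,x)\frac{dt}t. \]

Suppose that $T$ and $T'$ have the same box of radius $R\ge L_0/M^4$ around the lower left corners of $x$ and $x'$. Apply Lemma
\ref{l.swap} to the outer half of the box. The exchange does not alter the pair $T,T'$, and it interchanges the two events at the
centre. Hence $|p_{j,t}(T,x)-p_{j,t}(T',x')|\le\min(t\theta_j,CR^{-20})\le C\sqrt{t\theta_j}\,R^{-10}$, and
\begin{equation}\label{e.loc}
|u_k(T,x)-u_k(T',x')|\le CR^{-10}.
\end{equation}

Take $R=L_i/M^4$. By (\ref{e.loc}), up to an error $CL_i^{-10}$ per plaquette, the sum of $u_k$ over a cell of side $R$ in $F$ is a
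fixed function $g$ of the $3\times3$ block of such cells around it. The sum of $g$ over $F$ is $\calL^4g$, which is constant by
(T3). So the average of $u_k$ over a brick of level $i$ is $b_i+O(L_i^{-10})$, where $b_i$ depends neither on the brick nor on $T$.
Bricks of all levels occur, because joining the boundary of $\sigma^m(t)$ to one extra vertex gives a clean triangulation; we call
it a {\em cone}. A brick of level $i+1$ is a union of bricks of level $i$, so $|b_{i+1}-b_i|\le CL_i^{-10}$. Put $f_k=\lim b_i$.
The last assertion follows from $0\le u_{j+1}-u_j\le\theta_j$.
\eop

\begin{lemma}\label{l.P}
For large $\beta$ there is $\mu$ such that {\rm(P$_k$)} holds for all $k$. For this $\mu$ and all $T\in\calT_k$,
\begin{equation}\label{e.W}
\exp\big(-2\beta D(T)-C|T|L_k^{-10}\big)\le W_k(T)\le e^{-\beta D(T)/2}.
\end{equation}
\end{lemma}

\proof We first show that (P$_j$) for $j<k$, together with $|f_k|\le L_k^{-2}$, implies (P$_k$). For $k=0$ an insertion changes the
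terms $\mu-\psi$ of at most $CD(\gamma)$ triangles, and the assertion is clear.

Let $k\ge1$. Let $B$ be the $4\times4$ block of $T$ around the centre of $\gamma$, closed up by one extra vertex. The hole around
this vertex is too long to be an island at any level below $k$, so $B,B^\gamma\in\calT_k$. Apply Lemma \ref{l.swap} to $T^\gamma$ and
$B$, with the annulus formed by the plaquettes between distances $L_k/10$ and $2L_k/5$ from the disc. Since $L_0$ is large, a free
circuit exists with probability at least $1/2$. Hence
\[ W_k(T^\gamma)\,W_k(B)\le2\,W_k(T)\,W_k(B^\gamma). \]
Now compare the expressions (\ref{e.u}) for $B^\gamma$ and $B$. Cut both along the square at distance $L_k/2$ from the disc.

Outside this square there are at most $16L_k^2$ plaquettes. For each of them the two values of $u_k$ differ by at most $CL_k^{-10}$.
This follows as in (\ref{e.loc}), by applying Lemma \ref{l.swap} to $B^\gamma$ and $B$ in the same annulus. The defects outside the
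square contribute equally.

By Lemma \ref{l.pieces}(b), the inside of the square is in both cases a union of at most $CD(\gamma)$ triangles and bricks of level
below $k$. By (\ref{e.f}) and $|f_k|\le L_k^{-2}$, each contributes at most $C$ in absolute value, apart from the terms $-\beta$. So
\[ W_k(T^\gamma)/W_k(T)\le2\exp\big(-\beta D(\gamma)+CD(\gamma)\big), \]
which gives (P$_k$) for all $\beta$ above a threshold that does not depend on $k$.

Next we choose $\mu$. We construct nested closed intervals $I_k$ such that $|f_k|\le L_k^{-2}$ on $I_k$, and $f_k$ takes the values
$\pm L_k^{-2}$ at the two ends. We have $f_0=2K^2(\mu-c)$ with $|c|\le J$, which gives $I_0$. On $I_k$ the estimates
(P$_0$),\,\ldots,\,(P$_k$) hold. So each $W_{k+1}(T)$ is a convergent power series in $e^\mu$ with nonnegative coefficients, and is
continuous there. By Lemmas \ref{l.pieces} and \ref{l.free}, $f_{k+1}$ is the uniform limit of $M^{-2m}\log W_{k+1}$ evaluated on the
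cones over $\sigma^m(t)$, so it is continuous too. Since $|f_{k+1}-f_k|\le\theta_k<L_k^{-2}-L_{k+1}^{-2}$, the intermediate value
theorem provides $I_{k+1}\subset I_k$. Take $\mu\in\bigcap I_k$.

Now $f_k\to0$, so $|f_k|\le\sum_{j\ge k}\theta_j\le L_k^{-10}$. Cut $T\in\calT_k$ into bricks of level $k$ and pieces of lower level.
Lemmas \ref{l.pieces}(a) and \ref{l.free} give
\[ |\log W_k(T)+\beta D(T)|\le CD(T)+C|T|L_k^{-10}. \]
This proves the lower bound in (\ref{e.W}). It also proves the upper bound when $T$ is clean and $k$ is large. The general case follows
by filling islands, using (P$_j$) and $W_j\le W_{j+1}$.
\eop

\section{Triangulations of fixed size}

Fix $\mu$ as in Lemma \ref{l.P}. Give each unrooted triangulation the mass $\Q(T)=W_0(T)/|{\rm Aut}\,T|$. Then
$Z_ne^{\mu n}=3n\Q\{|T|=n\}$, and $T_n$ is obtained by conditioning $\Q$ on $|T|=n$ and choosing a uniform root. By Lemma \ref{l.gas},
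the event $T^{(k)}=S$ has mass $W_k(S)/|{\rm Aut}\,S|$, and on this event $T$ is produced by a random history of $S$. By (\ref{e.W}) and
Lemma \ref{l.count}, the total mass of $\Q$ is at most $1$ for large $\beta$.

\subsection{Proof of Theorem \ref{t.count}}

By Lemmas \ref{l.mom} and \ref{l.count},
\[ \sum_T|T|^{200}\Q(T)\le\sum_{S\ {\rm clean}}(2|S|)^{200}e^{-\beta D(S)/2}<\infty. \]
This gives the upper bound.

For the lower bound let $L=M^m$ be large. Stack $L$ copies of $\sigma^m(t)$ in a column, identify its left and right sides, and close
each end with a vertex. This triangulation $U$ has $V\sim2K^2L^3$ triangles. By (T1) and (T4), $D(U)\le CL^{1.01}$. Let $k$ be the last
level with $L_k\le L^{1/2}$. Passing to $U^{(k)}$ changes the size by at most $C_1D(U)L_k^2=o(V)$. By (\ref{e.W}),
$W_k(U^{(k)})\ge\exp(-C\beta L^{1.01})$.

With probability at least $1/2$, a random history of $U^{(k)}$ leaves a given brick of level $0$ untouched and produces a size in
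$[V/2,2V]$. So for some $n_m\in[V/2,2V]$, the triangulations of size $n_m$ that contain a cell of level $0$ have mass at least
$\exp(-C\beta n_m^{0.34})$.

The numbers $n_m$ grow geometrically. Hence every large even $n$ is a sum of numbers $n_m-2$, each used a bounded number of times, and a
bounded even remainder which is at least $2$. Join triangulations of the corresponding sizes in a chain, by connected sums along triangles
deep inside cells of level $0$. Adjust the size by subdividing one more such triangle a bounded number of times. Each operation changes
$\log W_0$ by at most $C\beta$. Multiplicities and automorphisms cost a factor $n^{O(\log n)}$. Therefore
\begin{equation}\label{e.lower}
\Q\{|T|=n\}\ge\exp(-n^{0.35})
\end{equation}
for large even $n$.
\eop

\subsection{Proof of Theorem \ref{t.flat}}

Call an event {\em negligible} if its intersection with $\{|T|=n\}$ has mass at most $\exp(-n^{0.36})$ for large $n$. By (\ref{e.lower}),
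its probability for $T_n$ tends to $0$. Let $k$ be the first level with $L_k\ge n^{0.1}$, and put $S=T^{(k)}$.

\medskip\noindent{\em Step 1: $S$ has few defects.}
If $|T|=n$, then $S$ is obtained from a clean triangulation by insertions of levels $j\ge k$. By (\ref{e.five}), each of them has at most
$5^{j+1}n\le L_j^{11}\le C^{D(\gamma)}$ possible centres. By Lemma \ref{l.count}, at most $C^D$ triangulations $S$ with $D$ defects can occur.
By (\ref{e.W}), the event $D(S)>n^{0.37}$ is negligible.

\medskip\noindent{\em Step 2: volume.}
Fix $S$ and couple its history with the variables $\xi_v$. Lemma \ref{l.mom} applies with $\lambda=n^{-1/4}$. The event
$\sum\xi_v>(|S|+n)/10$ has probability at most $e^{-\lambda n/10}$. So we may assume $n/2\le|S|\le2n$. For fixed $s\ge1$, the
Cauchy--Schwarz inequality gives
\[ \E\exp\big(\tfrac\lambda2\xi_v1_{\xi_v>s}\big)\le1+\tfrac\lambda2\E\big(\xi_v1_{\xi_v>s}e^{\lambda\xi_v/2}\big)\le1+\lambda/s. \]
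Hence, outside a negligible event,
\begin{equation}\label{e.ui}
\sum_v\xi_v1_{\xi_v>s}\le6n/s.
\end{equation}

\noindent{\em Step 3: the root lies at a good site.}
Call a site {\em deep} if it lies in a brick of $S$ of side at least $n^{0.31}$. By (\ref{e.depth}) and (\ref{e.par}), at most
$CD(S)n^{0.62}=o(n)$ sites are not deep. Call a deep site {\em good} if the boxes around it with dyadic radii in $[R_0,n^{0.305}]$ are all sparse.

Fix one such radius $R$. The sparseness of a box depends only on the variables in it, and each box meets at most $Cn^{0.61}$ of the others.
A sum of $N$ indicators whose dependency graph has degrees less than $b$ exceeds its mean by $y$ with probability at most
$\exp(-2y^2/(bN))$ \cite{J}. Take $y=n/\log^2n$ and use Lemma \ref{l.sparse}. Summing over $R$, we see that outside a negligible event at most
$(CR_0^{-20}+o(1))n$ sites are not good.

Attach a triangle of $T$ that comes from a plaquette of $S$ to the lower left corner of this plaquette. Attach an inserted triangle to the
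root of its tree. At most $D(S)$ triangles remain unattached, and a site $v$ receives at most $2K^2+\xi_v$. By (\ref{e.ui}) with $s=R_0$, the
root triangle of $T_n$ is attached to a good site with probability at least $1-C/R_0-o(1)$.

\medskip\noindent{\em Step 4: geometry around a good site $v$.}
Let $R_0$ be large and $R_0\le R\le n^{0.3}$. Take the box around $v$ with dyadic radius in $[100R,200R)$. A site $w$ outside it, at a distance
$b\le n^{0.305}/2$ from $v$, has $\xi_w\le(2b)^{1/4}$. All insertions have $L_j<n^{0.1}$. So by (\ref{e.touch}), the touched points in the central
half of the box lie in shadows of sites of the box.

Fill in the bounded complementary components of the union of these shadows, and call the components of the result {\em blots}. In the central
half of the box, $T$ coincides with $S$ outside the blots. A blot has diameter $O(R^{1/4})$. Sparseness, applied to the grid lines in a blot,
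shows that in $T$ it is replaced by $O(R^{1/2})$ triangles.

Let $y,z$ be vertices outside the blots and within $R$ plaquettes of $v$. Take a path of $l$ edges from $y$ to $z$, either in $S$ or in $T$, that
stays in the central half of the box. Its parts outside the blots, together with the boundaries of the maximal shadows in the outer connected
unions that define the blots it meets, form a connected set. If $\Pi$ is the sum of the half-sides of these shadows, sparseness gives
\[ \Pi\le\eta(2l/K+8\Pi)+O(R^{1/4}). \]
Going around the blots therefore costs at most $8K\Pi\le32\eta l+O(R^{1/4})$ extra edges, and yields a path that lies in both $S$ and $T$. The same
estimate shows that a path which leaves the central half is too long to be a geodesic. The flips in $S$ are at mutual distances at least $1/\eta$.
So, with an absolute constant $c$,
\begin{equation}\label{e.dist}
\big|\,d_T(y,z)-|y-z|_\triangle\,\big|\le c\eta\,|y-z|_\triangle+O(R^{1/4}).
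\end{equation}
Every vertex in a blot is within graph distance $O(R^{1/2})$ of a vertex outside the blots, in $S$ as well as in $T$. A triangle attached to $v$
lies in a plaquette at $v$ or in the blot containing $v$. This proves the Gromov--Hausdorff estimate, if $\eta$ is small and $R_0$ is large.

For the volume, the ball of radius $R$ lies over a square of side $cR/K$ plaquettes. Apply sparseness to each horizontal segment across this square.
The shadows cover at most a fraction $2\eta+o(1)$ of it, as $R\to\infty$. Apply sparseness to the union of all its grid lines. The insertions add at most
$c'\eta R^2+o(R^2)$ triangles, with $c'$ absolute. By (\ref{e.dist}), the ball has $(6+O(\eta)+o(1))R^2$ triangles, where the implied constant is absolute.
\eop

\subsection{Proof of Theorem \ref{t.plane}}

Theorem \ref{t.flat} bounds the volumes of balls, which gives tightness. Flatness at finitely many scales is a local event, so it passes to the limit.

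To find the norm, choose a site $v$ of $S$ uniformly. For $y\in\Z^2$ let $\phi(y)$ be the untouched site nearest to $v+y$, with ties broken
lexicographically. It is a vertex of $T_n$. Put $d(y,z)=d_{T_n}(\phi(y),\phi(z))$. By Steps 3 and 4, along a further subsequence the triangulation seen
from $\phi(0)$, the map $\phi$ and the function $d$ converge jointly in law. The limit $d$ is stationary under $\Z^2$, because all but $o(n)$ sites are deep.
In the limit, the following holds with probability at least $1-CR_0^{-20}$, for all $R\ge R_0$:
\begin{equation}\label{e.lip}
\big|\,d(y,z)-K|y-z|_\triangle\,\big|\le c\eta K|y-z|_\triangle+O(R^{1/2}),\qquad|y|,|z|\le R,
\end{equation}
and every vertex within distance $R$ of $\phi(0)$ is within $O(R^{1/2})$ of the image of $\phi$. In particular $\E d(0,y)<\infty$.

By Kingman's subadditive ergodic theorem, $d(z,z+my)/m$ converges almost surely to a limit $\|y\|$. By (\ref{e.lip}) the limit does not depend on $z$.
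By stationarity it is homogeneous and subadditive, and by (\ref{e.lip}) it extends to a norm on $\R^2$.

Fix $\alpha>0$ and finitely many vectors $y$ whose directions are $\alpha$-dense. Consider the points $z$ such that
$|d(z,z+my)-m\|y\||\le\alpha m$ for all these $y$ and all $m\ge m_1$. By the ergodic theorem their density tends to $1$ as $m_1\to\infty$. So for a large
$m_1$ they are $\alpha R$-dense in $[-R,R]^2$ for all large $R$. With (\ref{e.lip}) and the triangle inequality this gives
\[ \limsup_{R\to\infty}\ R^{-1}\max_{|y|,|z|\le R}\big|\,d(y,z)-\|y-z\|\,\big|\le C\alpha. \]
Hence the limit triangulation, rescaled, converges almost surely to $(\R^2,\|\cdot\|)$.

This property does not depend on the root. By (\ref{e.ui}), outside an event of probability $C/s+o(1)$, the site to which the root of $T_n$ is attached has
density at most $Cs$ with respect to the uniform choice of $v$. By Step 4 the distance from the root to the corresponding $\phi(0)$ is tight. So the property
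holds for $T_\infty$ with probability at least $1-C/s$, for every $s$.
\eop

\section{Universality}

Theorems \ref{t.flat}--\ref{t.count} show that the volume growth, the scaling limit and the counting exponent of pure gravity can all fail on an open set of
bounded finite-range interactions. A general universality theorem therefore needs a further hypothesis, such as smallness of the interaction. The choice of
type II plays no role. Fillings, insertions, cones, tubes and connected sums can all be performed within triangulations without multiple edges, so the same
proof covers type III.

Our interaction has a very large range. The theorems say nothing about weights that depend only on vertex degrees, and they do not conflict with the solution
of \cite{KSW}. We have not proved that the local limit is unique. Nor have we described $T_n$ at distances above $n^{0.3}$. That exponent is not optimal, but we
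expect that a different tile set is needed to reach $n^{1/2}$.

\begin{conjecture}
For some open set of bounded finite-range interactions, $T_n$ has diameter $n^{1/2+o(1)}$ with probability tending to one.
\end{conjecture}

\noindent{\bf Motivation.} Our tiles distinguish the four directions. The cheapest way we know to close them into a sphere is the long tube of Section 4.1, whose
width is about $n^{1/3}$. A tile set invariant under a half-turn would allow two large squares to be sewn along their boundaries with few defects.

\section*{Appendix}

\proofof{Lemma \ref{l.tiles}}
The self-reference and the use of overlapping windows are from \cite{DRS}. The paired wires and the second decoder serve to obtain (T3).

\medskip\noindent{\em Tiles.}
Let $M=2^q$ with $q$ large. An {\em instruction} is a subset of $\{0,1\}^4$. A {\em layout} $\iota$ assigns an instruction to each position in $(\Z/M\Z)^2$.
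A {\em base tiling} of a region assigns consecutive positions to its unit squares and bits to their edges, so that the four bits around a square with position $p$
belong to $\iota(p)$.

Let $\tau$ be the set of base tilings of the $5\times5$ window. Two adjacent tiles match if their windows agree on the overlap. A tile is a pair $(P,d)$, where $P$ is
the central position, $d\in\{0,1\}^E$, and $E$ is the set of edges of the window. Define the {\em table} $A(P)$ by $A_g(P)=1$ if $(P,g)\in\tau$, and $A_g(P)=0$ otherwise.
It depends only on the $25$ instructions around $P$.

Property (T2) holds for every layout. The tiles of the ring whose windows contain a given square form a connected set, so all twelve windows agree. The four corner windows
cover the whole region, and every pair of adjacent squares lies in one of them. So they define a base tiling, which determines the missing tiles.

\medskip\noindent{\em Layout.}
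We draw a circuit on a grid of $(M/16)^2$ {\em nodes}. Wires, crossings, junctions and gates are all instructions, and unused edges are forced to carry $0$. Then we replace
each node by a $16\times16$ square. It has the instruction of the node at $(8,8)$, four straight wires from there to the sides, and zeros elsewhere. The circuit holds the bits of
a pair $(P,d)$ and has three parts.

The {\em position part} computes $P+(1,0)$, $P+(0,1)$ and $A(P)$ from $P$, deterministically. It leads $P$ to the left and bottom sides, and the two increments to the opposite
places on the right and top sides.

The {\em data part} is made of cables. A {\em cable} for $u\in E$ is a pair of adjacent parallel straight wires of equal length, carrying $d_u$ and $1-d_u$. Cables meet only by
crossing each other completely. Where two cables for the same $u$ cross, the four nodes impose the appropriate equalities and inequalities. The cables for $u$ form a connected
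network with at least one such crossing. If $u$ belongs to the overlap with a neighbouring window, a cable for $u$ runs to the corresponding side. It arrives opposite to the cable
for the same edge of that window, with its wires in the same order.

There are two {\em decoders}. In each, one horizontal cable for every $u$ is crossed by vertical wires indexed by $g\in\{0,1\}^E$. Wire $g$ starts with the value $1$. At the lower
wire of cable $u$ it is multiplied by the indicator that this wire carries $g_u$, and it simply crosses the upper wire. In the first decoder the lower wires carry $d_u$. There wire
$g$ ends at a node which receives $A_g(P)$ and requires $1_{d=g}\le A_g(P)$. In the second decoder the lower wires carry $1-d_u$, and the vertical wires end freely. Apart from those
final nodes, the position part meets the other parts only by crossing cables completely, outside the decoders.

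The position part has to know $\iota$. We realize it as the space-time diagram of a universal Turing machine, drawn as a doubly periodic array of gates in a square whose side is a fixed
fraction of $M$. Its input consists of $P$, $q$ and a program $\pi$ that is supposed to compute $\iota$. The rest of the circuit has a number of gates and straight segments polynomial in
$q$ and the length of $\pi$. So the instruction at a given position is computable from $\pi$, $q$ and the position, in time polynomial in $q$ and the length of $\pi$. By Kleene's
recursion theorem, used as in \cite{DRS}, some program $\pi$ computes its own layout in time polynomial in $q$. For large $q$ the computation fits in the diagram. Fix such a $q$.

\medskip\noindent{\em Properties (T1) and (T4).}
The base tilings of the $M\times M$ square with position $0$ in the corner now correspond bijectively to the pairs $(P,d)$ with $A_d(P)=1$, that is, to $t\in\tau$. Each extends uniquely
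to a margin of width two, which contains only zeros and straight wires leaving the square. Its windows form the block $\sigma(t)$. Two such blocks match exactly when the bits on their common
side agree, and this says that the two tiles match. This proves (T1). A window without wires shows that $\tau$ is nonempty. Only $O(q)$ edges on a side can carry a nonzero bit, which gives
(T4) for large $q$.

\medskip\noindent{\em Property (T3).}
The circuit has two features.

(i) The four bits at a given node are either a function of $(A(P),d)$, or a function of $P$ and a single $d_u$. Each individual bit is a function of $(A(P),d)$ or a function of $P$.

(ii) For $(P,d)\in\tau$, the number of nodes with a given instruction and given bits depends only on $P$.

Feature (i) is clear from the construction. For (ii), the nodes along a cable, at its ends, and at its crossings with position wires come in pairs carrying both values. A crossing of two
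cables shows all four pairs of values, each with an instruction independent of $d$. In a decoder, let $u$ be the $i$th cable. Among the vertical wires with a prescribed value of $g_u$,
exactly $2^{|E|-i}$ arrive with the value $1$, whatever $d$ is. So the counts along this cable depend only on the bit on its lower wire, and this bit is opposite in the two decoders. The counts
between cables are constant. At the top of each decoder exactly one wire carries $1$, and in the first decoder it meets a table bit equal to $1$. This proves (ii).

Consider three spaces of functions of a tile $(P,d)$. Let $\calF_1$ consist of the functions of $P$. Let $\calF_2$ consist of the functions of $d$ and the $25$ instructions around $P$. Let
$\calF_3$ be spanned by the functions of $P$ and a single $d_u$.

A $3\times3$ block of tiles is a $7\times7$ base window. If it is centred in the $16\times16$ square of a node, its instructions and bits are determined by its place in that square and by the
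instruction and bits of that node. By the first half of (i), $\calL g\in\calF_2+\calF_3$ for every $g$. By the second half, $\calL\calF_3\subset\calF_1+\calF_2$. By (ii),
$\calL\calF_2\subset\calF_1$. Finally $\calL\calF_1$ consists of constants, since each position occurs once in $\sigma(t)$. So $\calL^4g$ is constant.
\eop

\proofof{Lemma \ref{l.sparse}}
We follow the method of \cite{CGGK}. By Lemma \ref{l.mom}, with probability at least $1-CR^{-38}$ all sites of the box have $\xi_v\le R^{1/5}$. Let $A$ be a large integer. For each dyadic
$s\le R^{1/5}$, cut the plane into squares of side $As^2$. The expected number of sites with $\xi_v\ge s$ in one square is at most $p=A^2(2\kappa)^{200}$.

A given family of $m$ squares contains at least $b=\lceil m+\log R\rceil$ such sites with probability at most $(mp)^b/b!\le(ep)^b$. At most $R^2c^m$ connected families of $m$ squares meet
the box, where $c$ denotes absolute constants. If $p$ is small, then with probability at least $1-cR^{-20}$, for every $s$ and $m$, each of these families contains at most $m+\log R$ such sites.

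Now take a connected set of length $\ell$. The sites with $s\le\xi_v<2s$ whose shadows meet it lie in a connected family of at most $c(1+\ell/(As^2))$ squares. So the sum of $\xi_v$ over the shadows
that meet the set is at most
\[ \sum_s2s\Big(c+\frac{c\ell}{As^2}+\log R\Big)\le\frac{4c\ell}A+4R^{1/5}(c+\log R). \]
Take $A\ge4c/\eta$, and then, by (\ref{e.small}), $\beta$ so large that $p$ is small. For large $R$ the last term is below $R^{1/4}$. Bounded $R$ is covered by the constant in the lemma.
\eop

\end{document}
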